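\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\gap}{gap}

\title{Domain decomposition and the optimal relaxation time\\ for sampling contingency tables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a universal factor, the worst-case relaxation time of the $2\times2$ heat-bath chain on $m\times n$ contingency tables. For all margins it is at most $10\binom m2\binom n2$, and there are margins for which it equals $\binom m2\binom n2$. We obtain the optimal order for the Diaconis--Gangolli walk and for the Gibbs sampler on transportation polytopes as well.

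The proof treats the chain as a randomized domain decomposition method for couplings. Its core is an inequality for three rows, proved by gluing local dual certificates without any loss. The same gluing shows that resampling two rows of a real table contracts the Wasserstein-2 distance, at a rate that depends only on the number of rows.
\end{abstract}

\section{Introduction}
\subsection{Motivation}

\paragraph{Random contingency tables.}
Let $\Omega(r,c)$ be the set of $m\times n$ matrices with non-negative integer entries, row sums $r$ and column sums $c$. Uniform samples from this set are needed to calibrate tests for two-way tables \cite{DE,DGa}. The classical way to produce them is to pick a random $2\times2$ block and modify it without changing its margins. The walk of Diaconis and Gangolli \cite{DGa} changes the four entries by $\pm1$. The heat-bath chain of Dyer and Greenhill \cite{DGr} resamples the block uniformly. The problem addressed here is to find the order of the worst-case relaxation time (the inverse spectral gap) of these chains, as a function of both dimensions.

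\paragraph{Earlier work.}
For two rows, path coupling gives a sharp bound for the heat-bath chain \cite{DGr}. Cryan, Dyer, Goldberg, Jerrum and Martin \cite{CDGJM} proved polynomial mixing for any fixed number of rows, with an exponent that grows with this number. Tables with sufficiently large margins can be sampled through the continuous polytope \cite{DKM,Morris}. Very recently, a polynomial-time sampler for arbitrary margins was given in \cite{OpenAI}, and approximate counting algorithms appear in \cite{OpenAI2,ChenLiu}. These results resolve the complexity of sampling, but they do not determine the relaxation time of the local chains.

The closest result is due to Fu, Qin and Wang \cite{FQW}. For matrices with entries in $\{0,1\}$ they show that the lazy swap chain has spectral gap at least $\binom m2^{-1}\binom n2^{-1}$, and they propose integer tables as the next target. They reduce the problem to three rows by an argument of Caputo \cite{Caputo}. A binary matrix with three rows has only two types of non-trivial columns, and their analysis rests on the resulting symmetry. In an integer table all column sums may be different, and this symmetry is lost.

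\paragraph{Domain decomposition.}
A table is a transport plan between $r$ and $c$. Benamou's domain decomposition algorithm \cite{Benamou} improves a plan by selecting a few source cells, freezing their joint target marginal, and solving the resulting small problem. Bonafini and Schmitzer \cite{BS} proved linear convergence of the entropic version. Their idea is to glue dual solutions of the small problems along overlaps into one global dual certificate, which bounds the distance to the optimum by the local decrements. They treat three cells first and general decompositions afterwards.

A heat-bath step is the same operation, with a uniform sample in place of the entropic minimizer, and our proof has a similar outline. The estimates are different. In \cite{BS} every overlap costs a factor that depends on a lower bound for the transport kernel, whereas we must glue arbitrarily many pieces at no cost.

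\subsection{Outline and contribution}

\paragraph{Preliminaries and definition of the chains.}
Section \ref{sec:background} fixes notation and records elementary comparisons. The chains are defined in Section \ref{sec:chains}.

\paragraph{Optimal relaxation time.}
Put $K=\binom m2\binom n2$. In Section \ref{sec:main} we prove that the relaxation time of the heat-bath chain is at most $10K$ for all margins (Theorem \ref{thm:main}). For the Diaconis--Gangolli walk it is at most $2K(L+1)^2$, where $L$ is the smaller of the second largest row sum and the second largest column sum. The examples in Section \ref{sec:examples} show that these bounds are optimal up to the factors $10$ and $\pi^2$, for every $m$, $n$ and $L$.

\paragraph{Three cells and an auxiliary row.}
Section \ref{sec:three} establishes a three-row inequality with constant one, provided that one of the rows has sum one. In Section \ref{sec:general} we show that this special case suffices: we attach such a row to an arbitrary table and then eliminate it.

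\paragraph{Transportation polytopes.}
Section \ref{sec:continuous} concerns real tables, including doubly stochastic matrices. The $2\times2$ Gibbs sampler has relaxation time at most $2K$, which is optimal up to the factor $2$. Resampling two full rows contracts the squared Wasserstein-2 distance by the factor $1-\binom m2^{-1}$, whatever $n$ and the margins are.

\section{Background}\label{sec:background}
\subsection{Setting and notation}
\begin{itemize}
\item Throughout, $m,n\ge2$, $K=\binom m2\binom n2$ and $\Omega=\Omega(r,c)$. Zero margins are allowed, and $L$ is as above. Statements about spectral gaps assume $|\Omega|\ge2$, which implies $L\geq1$.
\item Inner products and norms of functions on finite sets refer to counting measure. For $F:\Omega\to\R$ with mean $\bar F$ we write $V(F)=\|F-\bar F\|^2$.
\item A \emph{window} $W$ is a set of matrix positions. Its \emph{fibres} are the classes of tables in $\Omega$ that agree outside $W$. Averaging over fibres is an orthogonal projection $E_W$, and we put $R_W=\mathrm{Id}-E_W$. The decrement of one update is $\|F\|^2-\|E_WF\|^2=\|R_WF\|^2=\la F,R_WF\ra$.
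\item If $W$ consists of the rows $i$ and $k$ we write $E_{ik}$, $R_{ik}$. With $Q$ running over the $K$ blocks formed by two rows and two columns, set
\[ H=\sum_{1\le i<k\le m}R_{ik},\qquad H_\square=\sum_Q R_Q. \]
\item A \emph{swap} adds $\pm\left(\begin{smallmatrix}1&-1\\-1&1\end{smallmatrix}\right)$ to a block. We write $\mc D(F)=\sum(F(T)-F(T'))^2$, where the sum runs over unordered pairs $T,T'\in\Omega$ that differ by a swap.
\item For a symmetric Markov operator $P$, $\gap(P)$ is the largest constant with $\gap(P)\,V(F)\le\la F,(\mathrm{Id}-P)F\ra$ for all $F$.
\item Outside Section \ref{sec:continuous}, $[k,k']$ denotes an interval of integers, empty if $k'<k$, unless stated otherwise. The symbol $*$ denotes convolution on $\Z$.
\end{itemize}

\subsection{Elementary comparisons}
The following facts are known, and part (ii) is the two-row result of \cite{DGr}. Short proofs are included in the appendix.

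\begin{proposition}[Comparison of local energies]\label{prop:compare}\hfill
\begin{enumerate}[(i)]
\item Any two tables in $\Omega$ are connected by swaps within $\Omega$.
\item $\la F,HF\ra\le\la F,H_\square F\ra$.
\item $\frac14\mc D(F)\le\la F,H_\square F\ra\le\frac14(L+1)^2\,\mc D(F)$.
\end{enumerate}
\end{proposition}

\section{Randomized domain decomposition}\label{sec:chains}

\begin{definition}[Local chains]
Both chains choose a block $Q$ uniformly at random.
\begin{enumerate}[(i)]
\item The \emph{heat-bath chain} $P_\square$ replaces the current table by a uniform element of its $Q$-fibre.
\item The \emph{Diaconis--Gangolli walk} $P_\pm$ proposes one of the two swaps on $Q$, each with probability $\frac12$, and stays put if an entry would become negative.
\end{enumerate}
\end{definition}

Both operators are symmetric, and
\begin{equation}\label{eq:forms}
\mathrm{Id}-P_\square=\frac{1}{K}H_\square,\qquad \la F,(\mathrm{Id}-P_\pm)F\ra=\frac{1}{2K}\mc D(F).
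\end{equation}
In the language of \cite{BS}, the rows are the basic cells and the pairs of rows are the composite cells. The projection $E_{ik}$ freezes the column marginal of the composite cell $\{i,k\}$ and solves the sampling problem on that cell exactly. We analyse these row updates and return to blocks through Proposition \ref{prop:compare}.

\section{Optimal relaxation time}\label{sec:main}

\begin{theorem}[Spectral gap for arbitrary margins]\label{thm:main}
For all margins and all $F:\Omega\to\R$,
\begin{equation}\label{eq:main}
V(F)\le 2\la F,HF\ra+2\,\mc D(F).
\end{equation}
Consequently,
\begin{equation}\label{eq:gaps}
\gap(P_\square)\ge\frac1{10K},\qquad \gap(P_\pm)\ge\frac1{2K(L+1)^2}.
\end{equation}
From any initial table, the heat-bath chain is within total variation distance $\varepsilon$ of the uniform law after any number of steps that is at least $10K\big(mn\log(L+1)+\log(1/\varepsilon)\big)$.
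\end{theorem}

\begin{remark}[Proof strategy]
To bound $\|F\|^2$ by the local decrements $\|R_WF\|^2$ it is enough to write $F=\sum_Wu_W$ with $E_Wu_W=0$ and $\sum_W\|u_W\|^2\le\|F\|^2$. Such a family is our dual certificate. For three rows we build it by induction on the columns, gluing the certificates of smaller problems. The interface between these problems carries energy. We therefore prove a stronger inequality with an additional non-negative term, which pays for the interface exactly.
\end{remark}

\subsection{Three cells}\label{sec:three}

\begin{theorem}[Three rows, one of sum one]\label{thm:three}
Consider tables with three rows, labelled $0,1,2$, and arbitrary margins such that $r_0=1$. Then
\[ V(F)\le\la F,(R_{01}+R_{02}+R_{12})F\ra\qquad\text{for all }F. \]
\end{theorem}

We first introduce the objects used in the induction. Let $b_1,\dots,b_n$ be positive integers with sum $D$, and consider the box $\prod_j[0,b_j]\subset\Z^n$. The \emph{level} of a point is the sum of its coordinates. An \emph{edge} at level $x$ in direction $j$ is a pair $(X,X+e_j)$ of points of the box with $X$ at level $x$. Let $N(x)$ be the number of points at level $x$, and $n_j(x)$ the number of edges at level $x$ in direction $j$. Given $h\in\R^n$, put $C=\sum_jh_jn_j$.

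\begin{definition}[Strings and resolutions]\hfill
\begin{enumerate}[(i)]
\item A \emph{string} $t$ consists of integers $k\le k'$ and real \emph{charges} $p,q$. Its \emph{degree} is $k+k'$. We associate with it the functions
\[ N_t=\one_{[k,k']},\qquad C_t=p\,\one_{[k,k'-1]}+q\,\one_{[k-1,k']},\qquad Z_t=p^2\,\one_{[k,k'-1]}+q^2\,\one_{[k-1,k']}. \]
\item Let $\rho\in\Z$ and $\alpha,\beta\in\R$. A pair $(N,C)$ of functions on $\Z$ is \emph{balanced} at $(\rho,\alpha,\beta)$ if
\[ \alpha N(\rho)+\beta N(\rho+1)=C(\rho). \]
\item A \emph{resolution} of $(N,C)$ of degree $D$ at $(\rho,\alpha,\beta)$ is a finite family $\mc T$ of strings of degree $D$ such that $\sum_tN_t=N$ and $\sum_tC_t=C$ on $\Z$, and each $(N_t,C_t)$ is balanced at $(\rho,\alpha,\beta)$.
\end{enumerate}
\end{definition}

Without the charges, this is the symmetric chain decomposition of a box \cite{BTK}, or equivalently the Clebsch--Gordan rule.

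\begin{proposition}[Glued certificate]\label{prop:glue}
Suppose that the pair $(N,C)$ of a box is balanced at $(\rho,\alpha,\beta)$. Then there are functions $u,v$ on the edges at level $\rho$, and a resolution $\mc T$ of $(N,C)$ of degree $D$ at $(\rho,\alpha,\beta)$, such that:
\begin{enumerate}[(i)]
\item $u+v=h_j$ on every edge in direction $j$.
\item At each point of level $\rho$, the sum of $u$ over the outgoing edges is $\alpha$. At each point of level $\rho+1$, the sum of $v$ over the incoming edges is $\beta$.
\item One has
\begin{equation}\label{eq:energy}
\|u\|^2+\|v\|^2+\sum_{t\in\mc T}Z_t(\rho)\le\sum_jh_j^2\,n_j(\rho)+\alpha^2N(\rho)+\beta^2N(\rho+1).
\end{equation}
\end{enumerate}
\end{proposition}

The proof needs two lemmas, which describe the effect of appending a coordinate with range $[0,s]$, $s\ge1$, and with $h$-value $\eta$. This replaces $(N,C)$ by
\[ \tilde N=N*\one_{[0,s]},\qquad \tilde C=C*\one_{[0,s]}+\eta\,N*\one_{[0,s-1]}. \]
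Fix $(\rho,\alpha,\beta)$ and put $I=[\rho-s,\rho]$ and $I'=[\rho-s+1,\rho]$. Then
\begin{equation}\label{eq:tilde}
\tilde N(\rho)=\sum_{x\in I}N(x),\qquad \tilde N(\rho+1)=\sum_{x\in I}N(x+1),\qquad \tilde C(\rho)=\sum_{x\in I}C(x)+\eta\sum_{x\in I'}N(x).
\end{equation}

\begin{lemma}[Interface problem]\label{lem:interface}
Let $N$ be positive on an interval $[k,k']$ and zero elsewhere, and let $C$ vanish outside $[k-1,k']$. If $(\tilde N,\tilde C)$ is balanced at $(\rho,\alpha,\beta)$, the system
\begin{equation}\label{eq:system}
\begin{aligned}
A_x+B_x&=C(x)&&(x\in I),&\qquad A_{\rho-s}&=\alpha N(\rho-s),\\
A_x+B_{x-1}&=(\alpha+\beta-\eta)N(x)&&(x\in I'),& B_\rho&=\beta N(\rho+1)
\end{aligned}
\end{equation}
has a unique solution $(A_x,B_x)_{x\in I}$. It satisfies $A_x=0$ if $N(x)=0$, and $B_x=0$ if $N(x+1)=0$. With the convention $0/0=0$, define
\[ \mc W(N,C)=\sum_{x\in I}\Big(\frac{A_x^2}{N(x)}+\frac{B_x^2}{N(x+1)}\Big)+\sum_{x\in I'}\frac{(\alpha N(x)-A_x)^2+(\beta N(x)-B_{x-1})^2}{N(x)}. \]
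If $(N,C)$ is a finite sum of pairs $(N_t,C_t)$ that also satisfy these hypotheses, then
\[ \mc W(N,C)\le\sum_t\mc W(N_t,C_t). \]
\end{lemma}

\begin{proof}
Starting from $A_{\rho-s}$, the equations determine $B_{\rho-s},A_{\rho-s+1},\dots,B_\rho$ in turn. By \eqref{eq:tilde}, the prescribed value of $B_\rho$ is reached exactly when $(\tilde N,\tilde C)$ is balanced. This recursion gives $A_x=0$ for $x\le k-1$ and $B_x=0$ for $x\le k-2$. Running it backwards from $B_\rho$ gives $B_x=0$ for $x\ge k'$ and $A_x=0$ for $x\ge k'+1$.

By uniqueness, the solution for a sum of pairs is the sum of the solutions. The last claim follows by applying $(\sum_ty_t)^2/\sum_tw_t\le\sum_ty_t^2/w_t$ to each term of $\mc W$.
\end{proof}

\begin{lemma}[Energy identity for one string]\label{lem:string}
Let $t$ be a string of degree $D$ such that $(\tilde N_t,\tilde C_t)$ is balanced at $(\rho,\alpha,\beta)$. Then $(\tilde N_t,\tilde C_t)$ has a resolution $\mc T_t$ of degree $D+s$ at $(\rho,\alpha,\beta)$ with
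\begin{equation}\label{eq:string}
\mc W(N_t,C_t)+\sum_{t'\in\mc T_t}Z_{t'}(\rho)=\sum_{x\in I}Z_t(x)+\eta^2\sum_{x\in I'}N_t(x)+\alpha^2\tilde N_t(\rho)+\beta^2\tilde N_t(\rho+1).
\end{equation}
\end{lemma}

This is an explicit computation with arithmetic progressions, carried out in the appendix.

\begin{proof}[Proof of Proposition \ref{prop:glue}]
We use induction on the dimension of the box, for all $(\rho,\alpha,\beta)$ at once. In dimension zero there is one point and no edge, so $N=\one_{\{0\}}$ and $C=0$. Balance forces $\alpha=0$ if $\rho=0$ and $\beta=0$ if $\rho=-1$. The claim holds with one string, given by $k=k'=0$ and $p=q=0$.

Now let $N$, $C$, $n_j$, $D$ refer to a box for which the claim is known. Append a coordinate as above, and assume that $(\tilde N,\tilde C)$ is balanced at $(\rho,\alpha,\beta)$.

\emph{Step 1: local certificates.} Let $(A_x,B_x)$ solve \eqref{eq:system}, and put $\alpha_x=A_x/N(x)$ and $\beta_x=B_x/N(x+1)$. For $x\in I$ consider the copy of the old box on which the new coordinate equals $\rho-x$. It meets the levels $\rho$ and $\rho+1$ of the new box in its own levels $x$ and $x+1$. By \eqref{eq:system}, $(N,C)$ is balanced at $(x,\alpha_x,\beta_x)$. The induction hypothesis gives $u,v$ on the edges of this copy, together with a resolution $\mc T^x$.

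\emph{Step 2: gluing.} The remaining edges point in the new direction. For each $x\in I'$ there are $N(x)$ of them that join level $x$ of copy $x$ to level $x$ of copy $x-1$. On these we set
\[ u=\alpha-\alpha_x,\qquad v=\beta-\beta_{x-1}. \]
The equations on $I'$ in \eqref{eq:system} give $u+v=\eta$. Property (ii) holds by construction at points that meet a new edge, and by the two boundary equations in \eqref{eq:system} at the other points. Summing \eqref{eq:energy} over the copies and adding the energy of the new edges, we get
\begin{equation}\label{eq:glued}
\|u\|^2+\|v\|^2\le\sum_{j\text{ old}}h_j^2\sum_{x\in I}n_j(x)+\mc W(N,C)-\sum_{x\in I}\sum_{t\in\mc T^x}Z_t(x).
\end{equation}

\emph{Step 3: averaging the resolutions.} For $2k\le D$, each $\mc T^x$ has exactly $N(k)-N(k-1)$ strings with left end $k$. We may therefore index all $\mc T^x$ by one set $\mc T$, so that string $t$ has ends $k_t$ and $D-k_t$, and only its charges $p_t^x,q_t^x$ depend on $x$. Write $C_t^x$ and $Z_t^x$ for the corresponding functions.

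Put $J_k=[k,D-1-k]$, so that $C_t^x=p_t^x\one_{J_{k_t}}+q_t^x\one_{J_{k_t-1}}$. The non-zero functions $\one_{J_k}$ are linearly independent, and $\sum_tC^x_t=C$. Hence, whenever $J_k\neq\emptyset$, the number
\begin{equation}\label{eq:coeff}
\sum_{t:\,k_t=k}p_t^x+\sum_{t:\,k_t=k+1}q_t^x
\end{equation}
is the coefficient of $\one_{J_k}$ in $C$, and it does not depend on $x$.

Let $I_k=I\cap J_k$ if this set is non-empty, and $I_k=\{\rho\}$ otherwise. Give string $t$ the charge $p_t$ obtained by averaging $p_t^x$ over $x\in I_{k_t}$, and the charge $q_t$ obtained by averaging $q_t^x$ over $x\in I_{k_t-1}$. All terms in \eqref{eq:coeff} are averaged over the same set $I_k$, so $\sum_tC_t=C$ still holds. By the choice of the averages and Jensen's inequality,
\begin{equation}\label{eq:jensen}
\sum_{x\in I}C_t(x)=\sum_{x\in I}C_t^x(x),\qquad\sum_{x\in I}Z_t(x)\le\sum_{x\in I}Z_t^x(x).
\end{equation}
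The strings of $\mc T^x$ are balanced at $(x,\alpha_x,\beta_x)$, and $N_t(x)>0$ implies $N(x)>0$. So \eqref{eq:jensen} and \eqref{eq:system} give
\begin{align*}
\sum_{x\in I}C_t(x)&=\sum_{x\in I}\big(\alpha_xN_t(x)+\beta_xN_t(x+1)\big)\\
&=\alpha N_t(\rho-s)+\beta N_t(\rho+1)+(\alpha+\beta-\eta)\sum_{x\in I'}N_t(x).
\end{align*}
By \eqref{eq:tilde}, this says that $(\tilde N_t,\tilde C_t)$ is balanced at $(\rho,\alpha,\beta)$.

\emph{Step 4: cancellation.} Apply Lemma \ref{lem:string} to every $t\in\mc T$. The union $\tilde{\mc T}$ of the families $\mc T_t$ is a resolution of $(\tilde N,\tilde C)$ of degree $D+s$. By Lemma \ref{lem:interface}, \eqref{eq:jensen} and \eqref{eq:string}, the last two terms of \eqref{eq:glued} together are at most
\[ \sum_{t\in\mc T}\Big(\mc W(N_t,C_t)-\sum_{x\in I}Z_t(x)\Big)=\eta^2\sum_{x\in I'}N(x)+\alpha^2\tilde N(\rho)+\beta^2\tilde N(\rho+1)-\sum_{t'\in\tilde{\mc T}}Z_{t'}(\rho). \]
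At level $\rho$ the new box has $\sum_{x\in I}n_j(x)$ edges in an old direction $j$, and $\sum_{x\in I'}N(x)$ edges in the new direction. Thus \eqref{eq:energy} holds for the new box.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
Delete the columns with sum zero, let $b$ be the vector of the remaining column sums, and let $\rho=r_1$. A table has rows $e_j$, $X$ and $b-X-e_j$. We identify it with the edge $(X,X+e_j)$ at level $\rho$. The fibres of $E_{12}$, $E_{02}$ and $E_{01}$ are then the sets of edges with a common direction, a common lower end and a common upper end, respectively.

Let $F$ have mean zero. The function $E_{12}F$ takes a value $h_j$ on the edges of direction $j$ (put $h_j=0$ if there are none), and $C(\rho)=\sum_TF(T)=0$. Proposition \ref{prop:glue} with $\alpha=\beta=0$ gives
\[ E_{12}F=u+v,\qquad E_{02}u=0,\qquad E_{01}v=0,\qquad\|u\|^2+\|v\|^2\le\|E_{12}F\|^2. \]
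Therefore, by the Cauchy--Schwarz inequality,
\begin{align*}
\|F\|^2&=\la R_{12}F,R_{12}F\ra+\la R_{02}F,u\ra+\la R_{01}F,v\ra\\
&\le\big(\|R_{12}F\|^2+\|R_{02}F\|^2+\|R_{01}F\|^2\big)^{1/2}\big(\|R_{12}F\|^2+\|E_{12}F\|^2\big)^{1/2}.
\end{align*}
The last factor equals $\|F\|$, and the claim follows.
\end{proof}

\subsection{General decompositions}\label{sec:general}
A general table need not have a row of sum one, so we supply one.

\begin{definition}[Bordered tables]
Let $\Omega^+$ be the set of tables with rows $0,\dots,m$, columns $0,\dots,n$, the given margins $r,c$, and $r_0=c_0=1$. We identify $\Omega$ with $\{T\in\Omega^+:T_{00}=1\}$. On functions $\phi:\Omega^+\to\R$ define
\[ H_0=\sum_{i=1}^mR_{0i},\qquad H^+=\sum_{1\le i<k\le m}R_{ik}. \]
Let $S$ be the Schur complement of $H_0$ on $\Omega$, that is, the positive semidefinite operator with
\[ \la F,SF\ra=\min\big\{\la\phi,H_0\phi\ra:\ \phi|_\Omega=F\big\}. \]
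\end{definition}

A minimizer $\phi$ satisfies $H_0\phi=SF$ on $\Omega$ and $H_0\phi=0$ elsewhere. The updates in $H^+$ do not move row $0$, so $(H^+\phi)|_\Omega=H(\phi|_\Omega)$ for every $\phi$.

The next lemma is the squaring argument of \cite{Knabe,Caputo}, used as in \cite{FQW}, but summed only over the triples that contain row $0$.

\begin{lemma}[Overlaps with the auxiliary row]\label{lem:square}
For all $\phi:\Omega^+\to\R$,
\[ \la\phi,H_0\phi\ra\le\|H_0\phi\|^2+2\la H_0\phi,H^+\phi\ra. \]
\end{lemma}

\begin{proof}
Fix $1\le i<k\le m$ and put $G=R_{0i}+R_{0k}+R_{ik}$. Apply Theorem \ref{thm:three} on each fibre of the window formed by the rows $0,i,k$. It shows that $G$ has no eigenvalue strictly between $0$ and $1$, so $\|G\phi\|^2\ge\la\phi,G\phi\ra$. Since the three summands of $G$ are projections, this means
\[ \la R_{0i}\phi,R_{0k}\phi\ra+\la R_{0i}\phi+R_{0k}\phi,R_{ik}\phi\ra\ge0. \]
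For $l\notin\{0,i,k\}$ the projections $R_{0l}$ and $R_{ik}$ commute. Indeed, once the other rows and the column marginals of both pairs are fixed, they act on different factors of a product set. Hence $\la R_{0l}\phi,R_{ik}\phi\ra\ge0$, and so
\[ \la R_{0i}\phi,R_{0k}\phi\ra+\la H_0\phi,R_{ik}\phi\ra\ge0. \]
Sum over $i<k$ and use $2\sum_{i<k}\la R_{0i}\phi,R_{0k}\phi\ra=\|H_0\phi\|^2-\la\phi,H_0\phi\ra$.
\end{proof}

\begin{lemma}[Construction of an extension]\label{lem:extension}
For all $F:\Omega\to\R$ one has $\la F,SF\ra\le\mc D(F)$. Moreover, $SF=0$ if and only if $F$ is constant.
\end{lemma}

\begin{proof}
Define $\Pi:\Omega^+\to\Omega$ as follows. On $\Omega$ it is the identity. Otherwise $T_{i0}=T_{0j}=1$ for unique $i,j\ge1$, and $\Pi$ deletes the border and adds one to the entry $(i,j)$. We use the extension $\phi=F\circ\Pi$.

Consider a fibre of $E_{0k}$. On it the sum $w$ of the rows $0$ and $k$ is fixed. Its elements are indexed by the position $j$ of the unit in row $0$, which ranges over the support of $w$. If $w_0=1$, then $\Pi$ is constant on the fibre, and the fibre contributes nothing to $\la\phi,H_0\phi\ra$.

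If $w_0=0$, the unit of column $0$ lies in a fixed row $i\notin\{0,k\}$. The images under $\Pi$ are then
\[ T^{(j)}=U+e_{ij}-e_{kj}, \]
where $U$ is a fixed $m\times n$ matrix that, together with $(i,k)$, determines the fibre. Any two of these images differ by a swap. A fibre with $d\ge2$ elements contributes
\[ \frac1d\sum_{j<j'}\big(F(T^{(j)})-F(T^{(j')})\big)^2\le\frac12\sum_{j<j'}\big(F(T^{(j)})-F(T^{(j')})\big)^2. \]
A pair of tables that differ by a swap determines the set $\{i,k\}$. Once the order of $i$ and $k$ is chosen, it also determines $U$. So each pair occurs in at most two fibres, which proves $\la\phi,H_0\phi\ra\le\mc D(F)$.

In particular $S$ annihilates constants. Conversely, if $SF=0$, then $F$ has an extension that is constant on the fibres of every $E_{0i}$. A swap that lowers the entries $(i,j)$ and $(k,j')$ can be carried out by three moves inside such fibres. The unit of row $0$ moves from column $0$ to $j$ by an exchange with row $i$, then to $j'$ by an exchange with row $k$, and back to $0$ by an exchange with row $i$. So $F$ is invariant under swaps, and it is constant by Proposition \ref{prop:compare}(i).
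\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The symmetric operator $H+S$ annihilates constants. Let $F\neq0$ be an eigenfunction with mean zero and eigenvalue $\gamma$, and let $\phi$ be a minimizing extension of $F$. Since $H_0\phi$ is supported on $\Omega$ and equals $SF$ there, Lemma \ref{lem:square} gives
\[ \la F,SF\ra\le\|SF\|^2+2\la SF,HF\ra=2\gamma\la F,SF\ra-\|SF\|^2. \]
By Lemma \ref{lem:extension} we have $\la F,SF\ra>0$, and therefore $\gamma\ge\frac12$. Thus $V(F)\le2\la F,(H+S)F\ra$ for every $F$, and \eqref{eq:main} follows from Lemma \ref{lem:extension}.

By Proposition \ref{prop:compare}, the right-hand side of \eqref{eq:main} is at most $10\la F,H_\square F\ra$. It is also at most $(\frac12(L+1)^2+2)\mc D(F)\le(L+1)^2\mc D(F)$. With \eqref{eq:forms} this gives \eqref{eq:gaps}.

Finally, $P_\square$ is an average of orthogonal projections, so its eigenvalues are non-negative. The total variation distance after $\ell$ steps is therefore at most $|\Omega|^{1/2}\exp(-\ell/(10K))$. A table is determined by its entries outside a largest row and a largest column, and these entries are at most $L$. Hence $|\Omega|\le(L+1)^{mn}$, which yields the last claim.
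\end{proof}

\subsection{Worst-case examples}\label{sec:examples}

\begin{example}[One active block]
Let $r=(L,L,0,\dots,0)$ and $c=(L,L,0,\dots,0)$. Then $\Omega$ is a path with $L+1$ points, and only one block can change. Hence
\[ \gap(P_\square)=\frac1K,\qquad\gap(P_\pm)=\frac2K\sin^2\frac{\pi}{2(L+1)}\le\frac{\pi^2}{2K(L+1)^2}. \]
So the bounds \eqref{eq:gaps} are optimal up to the factors $10$ and $\pi^2$.
\end{example}

\begin{example}[Positive margins]\label{ex:positive}
Zero margins are not the cause of this behaviour. Let
\[ r=(M+n-2,M,1,\dots,1),\qquad c=(M+m-2,M,1,\dots,1),\qquad F(T)=T_{11}, \]
with $M>m+n$. All entries outside the upper left block are at most one. Given these entries, $F$ is uniform on an interval of length at least $M-m-n$, so its variance tends to infinity with $M$. Resampling any other block changes $F$ by at most one. Therefore $\la F,H_\square F\ra\le V(F)+K|\Omega|$, and $\gap(P_\square)\le(1+o(1))/K$ as $M\to\infty$. The same argument applies to real tables.
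\end{example}

\section{Transportation polytopes}\label{sec:continuous}
Let $r,c$ be positive real vectors with equal sums, and let $\mc P$ be the set of strictly positive real tables with these margins. The $2\times2$ \emph{Gibbs sampler} resamples a uniformly chosen block from the uniform law on its fibre. The \emph{two-row Gibbs sampler} $P_2$ does the same for a uniformly chosen pair of rows. Both are reversible for the uniform law on $\mc P$, and spectral gaps refer to $L^2$ of this law. We write $W_2$ for the Wasserstein-2 distance induced by the Euclidean norm $|\cdot|$ on vectors and matrices.

\begin{theorem}[Gibbs samplers]\label{thm:continuous}\hfill
\begin{enumerate}[(i)]
\item The $2\times2$ Gibbs sampler has spectral gap at least $1/(2K)$.
\item For all probability measures $\sigma,\sigma'$ on $\mc P$,
\[ W_2^2(\sigma P_2,\sigma'P_2)\le\Big(1-\tbinom m2^{-1}\Big)W_2^2(\sigma,\sigma'). \]
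\end{enumerate}
\end{theorem}

By Example \ref{ex:positive}, part (i) is optimal up to the factor $2$. Part (ii) follows the pattern of the Euclidean couplings for Kac's walk \cite{Oliveira} and for the simplex \cite{Smith}. The new ingredient is a continuous counterpart of Proposition \ref{prop:glue}. We will use the convexity of $W_2^2$ under mixtures \cite[Theorem 4.8]{Villani}: the squared distance between two mixtures with the same mixing measure is at most the average squared distance between their components.

\begin{lemma}[Slices of a box]\label{lem:slices}
For $a\in(0,\infty)^n$ and $|z|<\sum_ja_j$, let $\mu_{a,z}$ be the uniform law on $\{x\in\prod_j[-a_j,a_j]:\sum_jx_j=z\}$. Then $W_2(\mu_{a,z},\mu_{a',z})\le|a-a'|$ whenever both laws are defined.
\end{lemma}

\begin{proof}
\emph{Two coordinates.} For $\lambda,b>0$ and $|z|<\lambda+b$ put
\[ s=\lambda+b,\quad\delta=\lambda-b,\quad M=\max\{|z|,|\delta|\},\quad M'=\tfrac12\big(|z+\delta|-|z-\delta|\big). \]
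With $\theta$ uniform on the real interval $[-1,1]$, define
\[ y=\tfrac12\big(z+M'+\theta(s-M)\big),\qquad\Lambda=\tfrac12\big(s+M+\theta(s-M)\big). \]
Then $y$ is uniform on $\{y:|y|\le\lambda,\ |z-y|\le b\}$, and $\Lambda$ is uniform on $[M,s]$. Both intervals have length $s-M$.

On each of the four regions cut out by $z=\pm\delta$, the pair $(M,M')$ is a signed permutation of $(z,\delta)$. Increments within one region therefore satisfy
\begin{align*}
\E\big[dy^2+(dz-dy)^2+d\Lambda^2\big]&=\tfrac12dz^2+\tfrac12dM'^2+\tfrac16(ds-dM)^2+\tfrac14(ds+dM)^2+\tfrac1{12}(ds-dM)^2\\
&=dz^2+d\lambda^2+db^2.
\end{align*}
The parameter domain is convex and the map is continuous. Hence
\begin{equation}\label{eq:lip}
(\lambda,b,z)\mapsto(y,z-y,\Lambda)\quad\text{is $1$-Lipschitz with values in }L^2.
\end{equation}

\emph{A stronger claim.} Define measures $\mathsf m_a$ recursively. For $n=1$ let $\mathsf m_a$ be the unit mass at $a_1$. For $a=(\hat a,b)$ let
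\[ \mathsf m_a=\int\mathrm{Leb}|_{[|\lambda-b|,\lambda+b]}\ \mathsf m_{\hat a}(d\lambda). \]
The equality of lengths noted above shows, by induction, that the image of Lebesgue measure on the box under $x\mapsto\sum_jx_j$ has density $z\mapsto\mathsf m_a([|z|,\infty))$. Let $\nu_{a,z}$ be the normalized restriction of $\mathsf m_a$ to $[|z|,\infty)$. We claim that
\begin{equation}\label{eq:passive}
W_2^2(\mu_{a,z},\mu_{a',z'})+W_2^2(\nu_{a,z},\nu_{a',z'})\le|a-a'|^2+(z-z')^2.
\end{equation}
This implies the lemma, and it is an equality for $n=1$.

\emph{Induction.} For $a=(\hat a,b)$ let $(\lambda,y)$ have law proportional to $\one\{|y|\le\lambda,\ |z-y|\le b\}\,\mathsf m_{\hat a}(d\lambda)\,dy$. It has the following properties.
\begin{itemize}
\item Given $y$, the variable $\lambda$ has law $\nu_{\hat a,y}$.
\item If $\hat x$ is drawn from $\mu_{\hat a,y}$, then $(\hat x,z-y)$ has law $\mu_{a,z}$.
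\item Given $\lambda$, the variable $y$ can be generated from $\theta$ as above, and the accompanying $\Lambda$ has unconditional law $\nu_{a,z}$.
\end{itemize}
Do the same for $(a',z')$. Couple $\lambda$ and $\lambda'$ optimally, at squared cost $\Gamma$, and use one independent $\theta$ for both. By \eqref{eq:lip},
\[ \E(y-y')^2+\E\big((z-y)-(z'-y')\big)^2+W_2^2(\nu_{a,z},\nu_{a',z'})\le\Gamma+(b-b')^2+(z-z')^2. \]
Now apply the induction hypothesis to $(\hat a,y)$ and $(\hat a',y')$, and average over this coupling of $y$ and $y'$. Convexity gives
\[ W_2^2(\mu_{a,z},\mu_{a',z'})+\Gamma\le|\hat a-\hat a'|^2+\E(y-y')^2+\E\big((z-y)-(z'-y')\big)^2. \]
Adding the two inequalities proves \eqref{eq:passive}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:continuous}]
(i) Choose integer margins $r^{(\ell)},c^{(\ell)}$ with equal sums such that $r^{(\ell)}/\ell\to r$ and $c^{(\ell)}/\ell\to c$. For a smooth function $F$ on $\R^{m\times n}$, apply \eqref{eq:main} and Proposition \ref{prop:compare}(ii) to $T\mapsto F(T/\ell)$, and divide by the number of tables. The term $\mc D$ then becomes $O(\ell^{-2})$.

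The laws of $T/\ell$ converge weakly to the uniform law on $\mc P$, by Riemann sums in the $(m-1)(n-1)$ free entries. The average of $F$ over a discrete block fibre differs by $O(1/\ell)$, uniformly, from its average over the real segment with the same end points. The latter average is a continuous function on the set of non-negative matrices. In the limit we obtain $\operatorname{Var}F\le2\sum_Q\E(F-E_QF)^2$. Smooth functions are dense in $L^2$, so the claim follows.

(ii) Let $T,T'\in\mc P$, and let $\Delta_i$ be the rows of $\Delta=T-T'$. Update the same rows $i,k$ in both tables. The new rows of $T$ are $a+x$ and $a-x$, where $a=\frac12(T_i+T_k)$ and $x$ has law $\mu_{a,z}$ with $z=\frac12(r_i-r_k)$. The same holds for $T'$, with the same $z$. Under the coupling of Lemma \ref{lem:slices}, these two rows contribute
\[ 2|a-a'|^2+2\,\E|x-x'|^2\le4|a-a'|^2=|\Delta_i+\Delta_k|^2 \]
to the expected squared distance. The total is thus at most $|\Delta|^2+2\la\Delta_i,\Delta_k\ra$. Since $\sum_i\Delta_i=0$, we have $2\sum_{i<k}\la\Delta_i,\Delta_k\ra=-|\Delta|^2$. Averaging over the pairs proves the claim for point masses, and convexity extends it to all measures.
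\end{proof}

\section{Conclusion and outlook}
The worst-case relaxation time of the heat-bath chain on $m\times n$ contingency tables lies between $K$ and $10K$, and is thus of order $m^2n^2$. For the Diaconis--Gangolli walk the order is $m^2n^2L^2$.

We have not determined the exact constant. We conjecture that $\gap(P_\square)\ge1/K$, as in the binary case. By the reduction in \cite{Caputo,FQW}, this would follow if Theorem \ref{thm:three} held without the assumption $r_0=1$. Our bounds are optimal over all margins, but particular margins can relax faster. We also do not claim that the bound on the total variation mixing time is optimal.

\appendix
\section{Appendix}

\begin{proof}[Proof of Proposition \ref{prop:compare}]
(i) If $T\ne T'$, choose $(i,j)$ with $T_{ij}>T'_{ij}$, then $j'$ with $T_{ij'}<T'_{ij'}$, and then $k$ with $T_{kj'}>T'_{kj'}$. The swap that lowers $T_{ij}$ and $T_{kj'}$ stays in $\Omega$ and reduces the $\ell^1$ distance to $T'$.

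(ii) It suffices to show $V(F)\le\la F,H_\square F\ra$ for tables with two rows, and to apply this on each fibre of each $E_{ik}$. Such a table is a point $x$ of a fixed level of a box $\prod_j[0,b_j]$. The metric $\frac12\|x-x'\|_1$ is the path metric of the swaps.

Let $x'=x+e_1-e_2$, and update the same two columns in both tables. For the columns $\{1,2\}$ the results can be made equal. For columns disjoint from $\{1,2\}$ we use identical updates, and the distance stays one.

For the columns $\{1,j\}$ with $j>2$, the new values of $x_1$ and $x_1'$ are uniform on intervals $[A,B]$ and $[A',B']$ with $A'-A,\,B'-B\in\{0,1\}$. Generate them as $\lfloor A+\xi(B+1-A)\rfloor$ and $\lfloor A'+\xi(B'+1-A')\rfloor$, with one uniform real $\xi\in(0,1)$. They differ by $0$ or $1$, so the new difference of the tables is $e_j-e_2$ or $e_1-e_2$. The columns $\{2,j\}$ are treated in the same way.

Hence $P_\square$ contracts Lipschitz constants by the factor $1-\binom n2^{-1}$. Applied to a non-constant eigenfunction, this gives $\gap(P_\square)\ge\binom n2^{-1}$, as required.

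(iii) Each block fibre is a path of swaps with $\ell\le L+1$ points, and each swap belongs to exactly one such fibre. The non-zero eigenvalues of the Laplacian of this path lie between $4\sin^2(\pi/(2\ell))\ge4/\ell^2$ and $4$. Sum over all fibres.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:string}]
After a translation the string has ends $0$ and $d\ge0$, and charges $p,q$. The statement is invariant under the reflection that sends $\rho$ to $d+s-1-\rho$, exchanges $\alpha$ with $\beta$, and exchanges $A_x$ with $B_{d-1-x}$. We may thus assume
\[ 2\rho+1\le d+s. \]
Put $M=\min\{d,s\}$, $J_i=[i,d+s-1-i]$ and $\kappa=p+q+\eta-\alpha-\beta$.

\emph{The resolution.} The identity $\one_{[0,d]}*\one_{[0,s]}=\sum_{i=0}^M\one_{[i,d+s-i]}$ describes $\tilde N_t$. Applied to each of the three terms of $\tilde C_t$, it gives
\[ \tilde C_t=q\,\one_{J_{-1}}+(p+q+\eta)\sum_{i=0}^{M-1}\one_{J_i}+P_M\,\one_{J_M},\qquad P_M=\begin{cases}p&\text{if }d\ge s,\\q+\eta&\text{if }d<s.\end{cases} \]
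Here $J_M$ is empty if $d=s$. Let $\mc T_t$ consist of the strings with ends $i$ and $d+s-i$ and charges $(P_i,Q_i)$, for $0\le i\le M$, where
\[ Q_i=q+i\kappa\quad(i\le M),\qquad P_i=\alpha+\beta-Q_i\quad(i<M). \]
Since $Q_0=q$ and $P_i+Q_{i+1}=p+q+\eta$, these strings sum to $(\tilde N_t,\tilde C_t)$.

A string with $i\le\rho$ contains both $\rho$ and $\rho+1$, so it is balanced if $i<M$. Strings with $i>\rho+1$ are trivially balanced. At most one string remains, and it is balanced because the sum is. Thus $\mc T_t$ is a resolution.

Let $g=\tilde N_t(\rho)$ be the number of strings with $i\le\rho$. Each of them has $P_i+Q_i=\alpha+\beta$. If there is a string with $i=\rho+1$, its balance reads $Q_i=\beta$. Consequently,
\begin{equation}\label{eq:out}
\sum_{t'\in\mc T_t}Z_{t'}(\rho)-\alpha^2\tilde N_t(\rho)-\beta^2\tilde N_t(\rho+1)=2\sum_{i=0}^{g-1}(Q_i-\alpha)(Q_i-\beta).
\end{equation}

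\emph{The interface.} If $-1\in I$, then $A_{-1}=0$ and $B_{-1}=q$, so the terms with index $-1$ in the sums over $I$ in $\mc W$ and in $\sum_{x\in I}Z_t(x)$ cancel. This proves \eqref{eq:string} for $\rho<0$, where $g=0$.

Let $\rho\ge0$. The set $I\cap[0,d]=[x_0,x_1]$ has $g$ elements, where $x_0=\max\{0,\rho-s\}$ and $x_1=\min\{d,\rho\}$. On this set \eqref{eq:system} gives $A_{x+1}=A_x-\kappa$. For $0\le i<g$ put
\[ U_i=A_{x_1-i}=U_0+i\kappa,\qquad Y_i=\alpha-A_{x_0+i}=Y_0+i\kappa. \]
Then \eqref{eq:system} yields
\begin{equation}\label{eq:ends}
U_0=\begin{cases}p+q-\beta&\text{if }\rho<d,\\q&\text{if }\rho\ge d,\end{cases}\qquad
Y_0=\begin{cases}\eta+q-\beta&\text{if }\rho<s,\\0&\text{if }\rho\ge s,\end{cases}\qquad
U_0+Y_0+(g-1)\kappa=\alpha.
\end{equation}

For $x\in[x_0,x_1]$ we have $A_x^2+B_x^2-Z_t(x)=2(A_x-p)(A_x-q)$. For $x<d$ this follows from $A_x+B_x=p+q$, and for $x=d$ both sides vanish. For $x\in I'\cap[0,d]$ the numbers $\alpha-A_x$ and $\beta-B_{x-1}$ add up to $\eta$, so
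\[ (\alpha-A_x)^2+(\beta-B_{x-1})^2-\eta^2=2(\alpha-A_x)(\alpha-A_x-\eta). \]
The right-hand side vanishes at $x=\rho-s$ when this index lies in $[0,d]$, so it may be summed over all of $[x_0,x_1]$. Together with \eqref{eq:out}, this reduces \eqref{eq:string} to
\begin{equation}\label{eq:zero}
\sum_{i=0}^{g-1}\Big[(U_i-p)(U_i-q)+Y_i(Y_i-\eta)+(Q_i-\alpha)(Q_i-\beta)\Big]=0.
\end{equation}

\emph{The three cases.} Put $\omega=q-\beta$, so that $Q_i-\beta=\omega+i\kappa$. The inequalities $\rho\ge d$ and $\rho\ge s$ cannot both hold. We insert \eqref{eq:ends} in the remaining cases.
\begin{itemize}
\item If $\rho<d$ and $\rho<s$, then $\omega=-g\kappa$. All three products contain the factor $\omega+i\kappa$, and their other factors add up to $\omega+(3i+1)\kappa$. The summand in \eqref{eq:zero} is $\kappa^2(i-g)(3i+1-g)$.
\item If $s\le\rho<d$, then $\eta=g\kappa$. The second product is $\kappa^2i(i-g)$. The first and third contain the factor $\omega+i\kappa$, and their other factors add up to $(2i+1-g)\kappa$.
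\item If $d\le\rho<s$, then $p-q=g\kappa$. The first product is $\kappa^2i(i-g)$. The second and third contain the factor $\omega+i\kappa$, and their other factors add up to $(2i+1-g)\kappa$.
\end{itemize}
In the last two cases the summand is $\kappa^2i(3i+1-2g)+\omega\kappa(2i+1-g)$. So \eqref{eq:zero} follows from
\[ \sum_{i=0}^{g-1}(i-g)(3i+1-g)=\sum_{i=0}^{g-1}i(3i+1-2g)=\sum_{i=0}^{g-1}(2i+1-g)=0.\qedhere \]
\end{proof}

\end{document}
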